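\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\arccot}{arccot}

\title{Global bifurcation and fission for rotating gaseous stars}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a connected polytropic star in rigid rotation need not be axisymmetric, whatever the adiabatic exponent $\gamma>1$. For every large $n$ a continuum of equilibria with $n$-fold symmetry branches off from a toroidal star, and when $\gamma>6/5$ it reaches a configuration of $n$ separate bodies. For large $\gamma$ we also obtain gaseous counterparts of the figures of Jacobi and Poincar\'e. For $6/5<\gamma\le2$, instead, no such figure branches off from the sequence that starts at the spherical star, in agreement with the predictions of Jeans and James. The proofs use the fixed point index in cones of angularly monotone potentials.
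\end{abstract}

\maketitle

\section{Introduction}

A polytropic gas that rotates rigidly about the $x_3$ axis under its own gravity is described by
\begin{equation}\label{EP}
\begin{cases}
-\Delta U=4\pi\rho,\qquad \rho=W^q\,\mathbf 1_\Omega & \text{in }\R^3,\\
W:=U+\frac12\omega^2r^2-c>0 & \text{in }\Omega,\\
W=0\ \text{ on }\partial\Omega,\qquad U\to0\ \text{ at infinity}.
\end{cases}
\end{equation}
Here $r$ is the distance from the axis, $\Omega\ne\emptyset$ is an unknown bounded open set, $c$ is a constant, and $q=1/(\gamma-1)$, where $\gamma>1$ is the adiabatic exponent. The pressure $p=\rho^\gamma/(q+1)$ satisfies $\nabla p=\rho\nabla W$. Hence turning $\rho$ with angular velocity $\omega$ gives a solution of the Euler--Poisson equations. The limit case $q=0$, $\rho=\mathbf 1_\Omega$, is that of a homogeneous liquid.

For liquids the loss of axial symmetry is classical. Jacobi's triaxial ellipsoids branch off from Maclaurin's spheroids, and Poincar\'e \cite{Po} located further branching points, one with $n$-fold symmetry for each $n\ge3$. We refer to \cite{Ch}, and to \cite{Lic} for the rigorous local theory. Lyapunov \cite{Ly} also perturbed nondegenerate ellipsoids into slightly heterogeneous liquids, whose density is prescribed on the level surfaces and stays away from zero. These figures suggested the fission hypothesis, according to which a sequence of equilibria may lead from one body to several.

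For gases the picture comes from formal and numerical work. Jeans \cite{Je} estimated that Jacobi's branching survives only when $\gamma>2.2$, and James \cite{Ja} computed the threshold $q\approx0.808$, that is $\gamma\approx2.238$. Thin rings were expanded in series by Dyson \cite{Dy} for liquids and by Ostriker \cite{Os} for polytropes. Eriguchi and Hachisu \cite{EH} computed sequences joining liquid rings to systems of several bodies.

The rigorous theory has produced axisymmetric gaseous stars by minimization \cite{AB,Li} and by perturbation \cite{He,JM,SW1}. Global continuation, for suitable differential rotation laws, is carried out in \cite{SW2}. The known solutions without axial symmetry consist of bodies far apart from each other: see McCann \cite{Mc}, Jang and Seok \cite{JS} and, for stellar dynamics, Campos, del Pino and Dolbeault \cite{CDD}. As far as we know, the following questions have remained open. Must a connected polytropic star in rigid rotation be axisymmetric? Is there a continuum of equilibria along which it breaks into pieces? Does Jacobi's branching depend on $\gamma$ as Jeans predicted?

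We answer the first question for every $\gamma>1$, the second for $\gamma>6/5$, and the third for $6/5<\gamma\le2$ and for large $\gamma$. The method is the one applied by Amadori \cite{Am} to the H\'enon equation, after Dancer \cite{D83,D92}. One works in the cone of functions that are $2\pi/n$-periodic in the angle and monotone on half a period. The index of a symmetric solution in this cone is decided by a single principal eigenvalue, so the rest of the kernel is irrelevant. The monotonicity, moreover, persists along the whole branch, as it does for rotating vortex patches \cite{HMW}. We use it to follow the branch through a change of topology.

Section \ref{sec:stat} introduces the cones and states the results. Section \ref{sec:prel} studies the principal eigenvalue for soft gases, for Maclaurin's spheroids and for thin rings. Section \ref{sec:bif} computes the index and proves the theorems.

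\section{Statement of the main results}\label{sec:stat}

We use cylindrical coordinates $(r,\theta,x_3)$. Let $X$ be the space of the functions $U\in C^1(\R^3)$ which are even in $x_3$ and tend to zero at infinity together with their gradient, endowed with the $C^1$ norm. Let $X_0$ be the subspace of the axisymmetric ones. We set $S_n=\{r>0,\ 0<\theta<\pi/n\}$ and
\[
K_n=\{U\in X:\ U\text{ is even and $2\pi/n$-periodic in }\theta,\ \ \partial_\theta U\le0\text{ in }S_n\}.
\]
A \emph{star} is a pair $(\omega,U)\in[0,\infty)\times X$ which solves \eqref{EP} for some $\Omega$ and $c$. It is \emph{regular} if the effective gravity $\nabla W$ does not vanish on $\partial\Omega$. If $U\in K_n\setminus X_0$, the maximum principle gives $\partial_\theta U<0$ in $S_n$. So different values of $n$ yield different non-axisymmetric stars.

\begin{theorem}[Bifurcation and fission of rings]\label{teo:ring}
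Let $\gamma>1$. For every large $n$ there is a connected set $\cC_n$ of stars, with $\omega>0$ and $U\in K_n$, which has the following properties.
\begin{enumerate}[i)]
\item It contains an axisymmetric star and a sequence of non-axisymmetric stars converging to it. All of these are regular, and their sets $\Omega$ are solid tori.
\item If $\gamma>6/5$, it contains a regular star made of $n$ components, each diffeomorphic to a ball.
\end{enumerate}
\end{theorem}

The result carries over to stellar dynamics. For $k=q-\frac32>0$ and a suitable constant $c_k$, the function
\[
f(x,v)=c_k\big(W(x)-\tfrac12|v-\omega e_3\times x|^2\big)_+^k\,\mathbf 1_\Omega(x)
\]
has spatial density $\rho$. The bracket is Jacobi's integral, up to sign and an additive constant, so $f$ is constant along the orbits in the rotating frame. Thus \emph{i)} provides rigidly rotating, non-axisymmetric solutions of the Vlasov--Poisson system with compact connected support.

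Next we consider stars which contain the origin. Let $\mathcal R$ be the set of regular stars with $\Omega$ connected, $0\in\Omega$ and $W(0)=1$. The last condition only fixes the scaling. For $\gamma>6/5$ the set $\mathcal R$ contains the Lane--Emden sphere, with $\omega=0$. We call $\mathcal S$ the connected component of this sphere in the set of axisymmetric elements of $\mathcal R$.

\begin{theorem}[Bifurcation from spheroidal stars]\label{teo:jac}
For every $n\ge2$ there is $\gamma_n$ such that, if $\gamma>\gamma_n$, the set $\mathcal R\cap\{\omega>0\}$ has a closed connected subset $\mathcal D_n$, with $U\in K_n$, which has the following properties.
\begin{enumerate}[i)]
\item It contains an axisymmetric star $P_n$ and a sequence of non-axisymmetric stars converging to it, all diffeomorphic to a ball. As $\gamma\to\infty$, $P_n$ tends to a Maclaurin spheroid.
\item Either $\mathcal D_n$ is not compact, or it contains a second axisymmetric star, whose distance from $P_n$ is bounded below independently of $\gamma$.
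\item $P_2$ belongs to $\mathcal S$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Absence of bifurcation for soft gases]\label{teo:soft}
Let $6/5<\gamma\le2$.
\begin{enumerate}[i)]
\item No element of $\mathcal S$ is a limit of non-axisymmetric stars of $\mathcal R$ each of which is invariant under some nontrivial rotation about the axis.
\item On $\mathcal S$ the function $W$ is strictly convex in $r^2$, and $\rho$ is strictly decreasing in $r$ inside $\Omega$.
\end{enumerate}
\end{theorem}

Theorem \ref{teo:soft} places no restriction on the speed of rotation. On the other hand our $\gamma_2$ is not explicit, so James' threshold is not located. We make no claim on dynamical stability.

\section{Preliminaries on the computation of the principal eigenvalue}\label{sec:prel}

We write $\cN\nu(x)=\int|x-x'|^{-1}d\nu(x')$. This operator maps uniformly bounded densities, even in $x_3$ and supported in a fixed ball, into a compact subset of $X$. For such densities it turns a.e.\ convergence into convergence in $X$.

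Let $W\in C^1$, and let $\Omega$ be a bounded union of components of $\{W>0\}$ with $\nabla W\ne0$ on $\partial\Omega$. Then $W<0$ in $\overline Q\setminus\overline\Omega$ for some bounded neighborhood $Q$ of $\overline\Omega$. If $\widetilde W$ is close to $W$ in $C^1(\overline Q)$, the set $\{\widetilde W>0\}\cap Q$ is of the same kind and is diffeomorphic to $\Omega$. We define
\[
\mu=qW^{q-1}\mathbf 1_\Omega\,dx\quad\text{if }q>0,\qquad \mu=|\nabla W|^{-1}\mathcal H^2|_{\partial\Omega}\quad\text{if }q=0,
\]
so that $\nabla\rho=\mu\nabla W$. We say that $\mu_j\to\mu$ \emph{tamely} if the convergence is weak, the supports lie in a fixed ball, and $\mu_j(B_s(x))\le Cs^2$ for all $j,x,s$.

\begin{lemma}\label{lem:tame}
If $q_j\to q\ge0$ and $W_j\to W$ in $C^1(\overline Q)$, the associated measures converge tamely. If $\mu_j\to\mu$ tamely and the $h_j$ are continuous and uniformly bounded, then $\cN(h_j\mu_j)$ is precompact in the uniform norm. It converges to $\cN(h\mu)$ when $h_j\to h$ uniformly.
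\end{lemma}

\begin{proof}
On compact subsets of $\Omega$ the densities of $\mu_j$ converge uniformly. Cover $\partial\Omega$ by cubes, in each of which $|\partial_iW_j|\ge c>0$ for some $i$. There $\mu_j=\partial_i\rho_j/\partial_iW_j$, while $\rho_j$ is bounded, monotone in $x_i$ and a.e.\ convergent. Integration in $x_i$ gives the bound $Cs^2$, and weak convergence follows. For the second part we have
\begin{equation}\label{small}
\int_{B_\e(x)}|x-x'|^{-1}d\mu_j(x')\le C\e .
\end{equation}
So the kernel can be replaced by the continuous one $\min\{|x-x'|^{-1},\e^{-1}\}$, with a uniformly small error.
\end{proof}

Suppose that $\mu$ is invariant under the reflections in the faces of $S_n$. Let $G_n$ be the Dirichlet Green function of $-\Delta/4\pi$ in $S_n$, so that $0<G_n\le|x-x'|^{-1}$, and set
\[
Ah(x)=\int_{S_n}G_n(x,x')h(x')\,d\mu(x').
\]
If $h$ is odd under those reflections, then $Ah=\cN(h\mu)$ in $S_n$. The operator $A$ is positive and compact on bounded continuous functions. Its spectral radius $\lambda_n=\lambda_n(\mu)$ is positive, since $Ah\ge ch$ for a suitable bump function $h$. By the Krein--Rutman theorem $A\psi=\lambda_n\psi$ for some $\psi>0$ in $S_n$. The symmetry of $G_n$ gives
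\begin{equation}\label{pair}
\int_{S_n}(Ah)\,\psi\,d\mu=\lambda_n\int_{S_n}h\,\psi\,d\mu .
\end{equation}
Evaluating $A\psi$ at a minimum point of $\psi$ on a compact set $\Gamma\subset S_n$, and at a maximum point of $\psi$, we get
\begin{equation}\label{bounds}
\inf_{x\in\Gamma}\int_\Gamma G_n(x,\cdot)\,d\mu\le\lambda_n\le\sup_x\int_{S_n}\frac{d\mu(x')}{|x-x'|}.
\end{equation}

\begin{lemma}\label{lem:lambda}
\begin{enumerate}[i)]
\item If $Ah=\lambda h$ with $h\not\equiv0$ and $\lambda>0$, then $\lambda\le\lambda_n$. Equality holds if $h\ge0$.
\item $\lambda_n$ is continuous under tame convergence.
\item If $\mu$ is axisymmetric, then $\lambda_{n+1}<\lambda_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part \emph{i)} follows from \eqref{pair} applied to $|h|$. For \emph{ii)}, the numbers $\lambda_n(\mu_j)$ stay in a compact subset of $(0,\infty)$ by \eqref{bounds}. By Lemma \ref{lem:tame} the eigenfunctions, normalized in the uniform norm, subconverge to a nonnegative eigenfunction for $\mu$, and \emph{i)} applies. For \emph{iii)}, note that $G_{n+1}<G_n$ in $S_{n+1}$, and apply \eqref{pair} in $S_{n+1}$ to the eigenfunction of $S_n$.
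\end{proof}

We begin with soft gases, for which $w\mapsto w_+^q$ is convex. The use of convexity to obtain symmetry is familiar in semilinear problems, see \cite{Pa}.

\begin{lemma}\label{lem:convex}
Let $q\ge1$. Every axisymmetric regular star has $\lambda_2\ne1$. If $\lambda_2<1$, then $W$ is strictly convex in $r^2$.
\end{lemma}

\begin{proof}
Since $\rho$ is Lipschitz, $W$ is of class $C^2$. Let $\mu'$ be the measure associated with the exponent $q-1$. The centrifugal term has no mixed derivative, so $\phi:=\partial_{12}U=\partial_{12}W$, and
\[
\partial_{12}\rho=\phi\,\mu+\nu,\qquad \nu=q\,\partial_1W\,\partial_2W\,\mu'=q(\partial_rW)^2\sin\theta\cos\theta\,\mu' .
\]
Both $\phi$ and $\nu$ are odd across the faces of $S_2$, and $\nu\ge0$ in $S_2$. Moreover $\nu(S_2)>0$, because $\partial_rW\ne0$ at the points of $\overline\Omega$ farthest from the axis. Hence $\phi=A\phi+\int_{S_2}G_2\,d\nu$, and
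\[
(1-\lambda_2)\int_{S_2}\phi\,\psi\,d\mu=\lambda_2\int_{S_2}\psi\,d\nu>0 .
\]
Thus $\lambda_2\neq1$. The negative part of $\phi$ satisfies $\phi_-\le A\phi_-$. If $\lambda_2<1$, it vanishes $\mu$-a.e.\ in $S_2$ by \eqref{pair}, and then $\phi>0$ in $S_2$. Finally $\phi=x_1x_2(r^{-1}\partial_r)^2W$.
\end{proof}

We turn to $q=0$. Each spheroid $E$ with semiaxes $k\sqrt{1+\xi^2}$, $k\sqrt{1+\xi^2}$, $k\xi$, where $\xi>0$, is a star with
\[
\omega^2=2\pi\xi\big[(1+3\xi^2)\arccot\xi-3\xi\big]>0 ,
\]
see \cite{Ch}. We choose $k$ so that $W(0)=1$. Inside $E$ the function $1-W$ is then the quadratic form which defines $E$. The ball corresponds to $\xi=\infty$, $\omega=0$. We call $E$ \emph{nondegenerate} if $h=0$ is the only continuous axisymmetric solution, even in $x_3$, of
\begin{equation}\label{lin}
h=\cN\big((h-h(0))\mu\big).
\end{equation}

\begin{lemma}\label{lem:mac}
For every $n\ge2$ there is a nondegenerate spheroid $\xi=\xi_n$ at which $\lambda_n-1$ has an isolated zero and changes sign. Moreover one can take $\xi_2>1/\sqrt3$, and all the spheroids with $1/\sqrt3\le\xi\le\infty$ are nondegenerate.
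\end{lemma}

\begin{proof}
We first recall Poincar\'e's computation of the spectrum. Set $r=k\sqrt{(1+s^2)(1-\zeta^2)}$ and $x_3=ks\zeta$. On $\partial E=\{s=\xi\}$ the measure $\mu$ is a constant multiple of $d\zeta\,d\theta$. Let $Y(\zeta,\theta)$ be a spherical harmonic of degree $\ell$ and order $m$, and let $p(s)Y$ be the corresponding harmonic polynomial. The exterior harmonic function is $Yp(s)\int_s^\infty(1+\sigma^2)^{-1}p(\sigma)^{-2}d\sigma$. The flux element on $\partial E$ is $k(1+\xi^2)\partial_s\,d\zeta\,d\theta$. Matching the two functions gives $\cN(Y\mu)=CF_\ell^mY$ on $\partial E$, where $C$ does not depend on $Y$ and
\[
F_\ell^m(\xi)=p(\xi)^2\int_\xi^\infty\frac{ds}{(1+s^2)p(s)^2}\sim\frac1{(2\ell+1)\xi}\quad\text{as }\xi\to\infty .
\]
We have $\partial_3W=\cN(\mu\,\partial_3W)$, and $\partial_3W$ is a multiple of $\zeta$ on $\partial E$. Therefore $1/C=F_1^0=\xi-\xi^2\arccot\xi$.

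The harmonic $(1-\zeta^2)^{n/2}\sin n\theta$ is positive in $S_n$, and for it $p=(1+s^2)^{n/2}$. So $\lambda_n=F_n^n/F_1^0$. This analytic function tends to $\infty$ as $\xi\to0$ and to $3/(2n+1)<1$ as $\xi\to\infty$. Hence $\lambda_n-1$ changes sign at some isolated zero $\xi_n$.

For $m=0$ and even $\ell$ we have $p(s)=P_\ell(is)$, with $P_\ell$ the Legendre polynomial. Suppose that $F_\ell^0\ne F_1^0$ for all even $\ell\ge2$, and let $h$ solve \eqref{lin}. Expanding in Legendre polynomials, we see that $h-h(0)$ is constant on $\partial E$. It is harmonic in $E$ and vanishes at the origin, so it is zero on $\overline E$. Then $h=0$, and $E$ is nondegenerate.

The usual reduction formulas give
\[
F_n^n-F_1^0=a\arccot\xi-b,\qquad F_\ell^0-F_1^0=\tilde a\arccot\xi-\tilde b .
\]
Here $b,\tilde b$ are polynomials with rational coefficients, and
\[
a=c_n(1+\xi^2)^n+\xi^2,\qquad \tilde a=P_\ell(i\xi)^2+\xi^2,\qquad c_n=4^{-n}\tbinom{2n}{n}<1 .
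\]
Let $k_\ell\ge1$ be the leading coefficient of $P_\ell$. As $\xi\to\infty$,
\[
\arccot\xi-\frac ba\sim\frac{\frac1{2n+1}-\frac13}{c_n\,\xi^{2n+1}},\qquad
\arccot\xi-\frac{\tilde b}{\tilde a}\sim\frac{\frac1{2\ell+1}-\frac13}{k_\ell^2\,\xi^{2\ell+1}},
\]
so $b/a\not\equiv\tilde b/\tilde a$. If $F_\ell^0(\xi_n)=F_1^0(\xi_n)$, then $\xi_n$ is a root of $b\tilde a-\tilde ba$, hence algebraic. So is $\vartheta=\arccot\xi_n=b/a\ne0$, and so is $e^{2i\vartheta}=(\xi_n+i)/(\xi_n-i)$. This contradicts Lindemann's theorem that $e^z$ is transcendental for algebraic $z\neq0$.

At $\xi=1/\sqrt3$ one finds $F_2^2-F_1^0=\frac\pi3-\frac{7\sqrt3}{12}>0$, so we can take $\xi_2>1/\sqrt3$. For even $\ell\ge2$ we have $|P_\ell(is)|=k_\ell\prod(s^2+z_j^2)$, where the $z_j$ are the positive zeros of $P_\ell$. Gauss quadrature applied to $z^2$ shows that $\min z_j^2\le1/3$. Hence $|P_\ell(is)|/s$ increases for $s\ge1/\sqrt3$. Since $p=s$ for $F_1^0$, this gives $F_\ell^0<F_1^0$ for $\xi\ge1/\sqrt3$. For the ball the eigenvalues are $3/(2\ell+1)$, which differ from $1$ for even $\ell$.
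\end{proof}

For rings we need a criterion that also applies to stars which are not regular. Let $0<\e<1\le\Lambda$, and let $\Gamma$ be a closed circular cylinder of radius $\e$ and length $2\Lambda$ whose center $z$ satisfies $\overline B_{3\Lambda}(z)\subset S_n$. Then $G_n\ge|x-x'|^{-1}-\Lambda^{-1}$ on $\Gamma\times\Gamma$. If $q>0$ and $\e<W<2$ on $\Gamma$, it follows that
\begin{equation}\label{tube}
\inf_{x\in\Gamma}\int_\Gamma G_n(x,\cdot)\,qW^{q-1}dx'\ge c_\e\log\Lambda-C_\e .
\end{equation}
We fix $\Lambda=\Lambda(\e)$ so that the right-hand side exceeds $1$. A cylinder $\Gamma\subset\Omega$ with all these properties, for some $\e$, is called a \emph{long tube}.

\begin{lemma}\label{lem:tube}
A star with $U\in K_n$ which contains a long tube is axisymmetric. If it is regular, then $\lambda_n>1$.
\end{lemma}

\begin{proof}
The function $V=-\partial_\theta U$ satisfies $-\Delta V=-4\pi\partial_\theta\rho\ge0$ in $S_n$, and vanishes on $\partial S_n$ and at infinity. So either $V\equiv0$, or $V>0$ and $V\ge\int_\Gamma G_n\,qW^{q-1}V\,dx'$. The latter contradicts \eqref{tube} at a minimum point of $V$ on $\Gamma$. The last assertion follows from \eqref{bounds}.
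\end{proof}

Thin rings will converge to the following objects. A \emph{profile} of half period $L$ is a $C^1$ solution $w(|y|,s)$ of
\[
-\Delta w=4\pi w_+^q\quad\text{in }\R^2\times\R,\qquad w(0)=1,
\]
which is even and $2L$-periodic in $s$, nonincreasing in $s\in(0,L)$, and has $\partial_{|y|}w<0$ for $y\ne0$. In particular $w\le1$. The only profile independent of $s$ is the radial solution $w_0$ in the plane. It changes sign, since positive superharmonic functions in $\R^2$ are constant. Long tubes of a profile are defined with the slab $\{0<s<L\}$ in place of $S_n$.

\begin{lemma}\label{lem:prof}
Let $q>0$. There are $L_2$ and $R$ with the following properties.
\begin{enumerate}[i)]
\item $w_0$, seen as a profile of half period $L_2$, contains a long tube. If $q<5$, so does every profile of half period $L_2$ with $w(0,L_2)\ge0$.
\item Every profile of half period $L\le L_2$ is negative for $|y|\ge R-1$.
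\end{enumerate}
\end{lemma}

\begin{proof}
The function $1-w$ is nonnegative and its Laplacian lies in $[0,4\pi]$. By Harnack's inequality and interior estimates, on any ball centered at a point where $w\ge0$ the $C^{1,1/2}$ norm of $w$ is bounded in terms of the radius only.

\emph{i)} The claim on $w_0$ is clear for all large $L_2$. Let $q<5$, and suppose that there are profiles $w_j$ without long tubes, with half periods $L_j\to\infty$ and $w_j(0,L_j)\ge0$. A subsequence converges to an entire solution $w$, which is even in $s$, nonincreasing for $s>0$, and has $w(0,s)\ge0$. As $s\to\infty$, $w(\cdot,s)$ decreases to a planar solution $\bar w$ with $\max\bar w=\bar w(0)\ge0$.

If $\bar w(0)>0$, then $w>\e$ on $\{|y|\le\e\}\times\R$ for some $\e$, and $w_j$ contains a long tube for large $j$. If $\bar w(0)=0$, then $\bar w$ is harmonic and attains its maximum, so $\bar w\equiv0$. Hence $w\ge0$, and $w>0$ by the maximum principle. But $-\Delta w=4\pi w^q$ has no positive solution in $\R^3$ for $1<q<5$, by \cite{GS}. For $q\le1$ we would have $-\Delta w\ge4\pi w$, which is impossible in large balls.

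\emph{ii)} Let $m(|y|)$ be the mean of $w$ over a period. Since $w\ge1/2$ on a fixed ball about the origin, the equation gives $-\varrho\,m'(\varrho)\ge c$ for $\varrho\ge1$, with $c=c(L_2,q)>0$. Thus $m(\varrho)\le1-c\log\varrho$. On the other hand $w(y,s)\ge0$ implies $m(|y|)\ge-C(L_2)$, and this bounds $|y|$.
\end{proof}

\section{Global bifurcation}\label{sec:bif}

We write \eqref{EP} as a fixed point problem for $T(t,U)=\cN(W^q\mathbf 1_\Omega)$, where $W$ and $\Omega$ are built from $(t,U)$ in one of two ways. Fixing the constants through conditions at given points is the device of the self-consistent field method \cite{Ha}.

In the \emph{spheroidal setting} $t=\omega^2$ and
\[
W=1+U-U(0)+\tfrac12tr^2 .
\]
The set $\Omega$ is the component of $\{W>0\}$ containing the origin. The map $T$ is defined when $\Omega$ is bounded and $\nabla W\ne0$ on $\partial\Omega$, and it is continuous also in $q\ge0$. We let $\cO$ be the set of such pairs in $(0,\infty)\times K_n$.

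In the \emph{annular setting} $q>0$, $R$ is given by Lemma \ref{lem:prof}, and $t>2R$. We put $o=(t,0,0)$, $y=(r-t,x_3)$, $Q_t=\{|y|<R\}$, and
\[
\kappa=-\partial_1U(o)/t,\qquad W=1+U-U(o)+\tfrac12\kappa(r^2-t^2),\qquad \Omega=\{W>0\}\cap Q_t .
\]
Now $\cO$ is the set of pairs with $U\in K_n$, $\kappa>0$, $W<2$ in $\overline Q_t$ and $W<0$ on $\partial Q_t$. Here $\omega^2=\kappa$.

In both cases $\cO$ is open in $\R\times K_n$, the map $T$ is continuous and locally compact, and its fixed points are stars. It preserves $X_0$. It also preserves $K_n$: the density is nonincreasing in $\theta$ in $S_n$, so $-\partial_\theta T(t,U)$ is superharmonic there and vanishes on the boundary and at infinity. If $\nabla W\ne0$ on $\partial\Omega$, we have more precisely
\begin{equation}\label{key}
-\partial_\theta T(t,U)=AV,\qquad V=-\partial_\theta U .
\end{equation}
By Lemma \ref{lem:lambda}, a non-axisymmetric regular fixed point thus has $\lambda_n=1$.

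We use the fixed point index on closed convex sets, with its additivity, homotopy, reduction and commutativity properties \cite{GD}. The next lemma is the counterpart of the index formula in \cite{D83,Am}. We give a proof that requires no differentiability of $T$.

\begin{lemma}\label{lem:index}
Fix $t$. Let $\cA_t$ be a compact set of regular axisymmetric fixed points, relatively open among the axisymmetric fixed points. If $\lambda_n<1$ on $\cA_t$, or $\lambda_n>1$ on $\cA_t$, then $\cA_t$ is isolated in $K_n$, and
\[
\ind_{K_n}\cA_t=\begin{cases}\ind_{X_0}\cA_t&\text{if }\lambda_n<1,\\ 0&\text{if }\lambda_n>1.\end{cases}
\]
\end{lemma}

\begin{proof}
Take a bounded neighborhood of $\cA_t$ in $K_n$ on whose closure $T$ is compact, $\Omega$ is regular, $\lambda_n-1$ keeps its sign, and there are no further axisymmetric fixed points.

Let $\lambda_n<1$, and let $P$ be the average over the rotations about the axis. For $0\le\tau\le1$, a fixed point of $\tau T+(1-\tau)PT$ satisfies $V=\tau AV$ by \eqref{key}. Then $V=0$ by \eqref{pair}, so the point lies in $\cA_t$. The index is therefore that of $PT$. This map takes values in $X_0$ and equals $T$ there, and the reduction property applies.

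Let $\lambda_n>1$, and set $g=r^ne^{-|x|^2}\cos n\theta\in K_n$. For $\tau\ge0$, a fixed point of $T+\tau g$ satisfies
\[
(1-\lambda_n)\int_{S_n}V\psi\,d\mu=\tau\int_{S_n}|\partial_\theta g|\,\psi\,d\mu .
\]
This forces $\tau=0$ and $V=0$. So the homotopy is admissible and has no fixed points for $\tau>0$, and the index is zero.
\end{proof}

Let $\Sigma$ be the closure in $\cO$ of the set of non-axisymmetric fixed points.

\begin{proposition}\label{prop:bif}
Let $\cA\subset\cO\cap([a,b]\times X_0)$ be a compact set of regular fixed points, relatively open among the axisymmetric fixed points with $t\in[a,b]$. Assume that $\ind_{X_0}\cA_a\ne0$, that $\lambda_n<1$ on one of the slices $\cA_a,\cA_b$, and that $\lambda_n>1$ on the other. Then some component $\cC$ of $\Sigma$ meets $\cA$ and either is not compact or contains an axisymmetric point outside $\cA$. Some point of $\cA$ is a limit of non-axisymmetric points of $\cC$.
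\end{proposition}

\begin{proof}
By continuity $\lambda_n=1$ on $\Sigma\cap\cA$, so this set lies in $\{a<t<b\}$. Hence the set $B$ of the axisymmetric points of $\Sigma\setminus\cA$ is closed.

Suppose that every component of $\Sigma$ which meets $\cA$ is compact and misses $B$. The space $\Sigma$ is locally compact, and a compact component of such a space has arbitrarily small compact open neighborhoods. Covering $\Sigma\cap\cA$ by finitely many of these, we obtain a compact, relatively open set $\Sigma'\subset\Sigma\setminus B$ which contains $\Sigma\cap\cA$.

Over $[a,b]$ the set $\Sigma'\cup\cA$ is compact and relatively open among all the fixed points in $K_n$. Therefore
\[
\ind_{K_n}\Sigma'_a+\ind_{K_n}\cA_a=\ind_{K_n}\Sigma'_b+\ind_{K_n}\cA_b .
\]
Over $\{t\le a\}$ and over $\{t\ge b\}$ the set $\Sigma'$ has no axisymmetric points, so it is by itself compact and relatively open. Its slices are eventually empty, hence $\ind_{K_n}\Sigma'_a=\ind_{K_n}\Sigma'_b=0$. Since $\ind_{X_0}\cA_b=\ind_{X_0}\cA_a\ne0$, this contradicts Lemma \ref{lem:index}.

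If the last assertion failed, $\cC\cap\cA$ would be open and closed in $\cC$. Then $\cC$ would be a compact subset of $\cA$, which has been excluded.
\end{proof}

We first work in the annular setting. A pair $(t,U)$ with $U\in K_n$ is called \emph{admissible} if $U=\cN(W_+^q\mathbf 1_{Q_t})$, $W\le2$ in $Q_t$ and $W\le0$ on $\partial Q_t$. Limits of fixed points in $\cO$ with $t>2R$ are admissible.

\begin{lemma}\label{lem:limit}
Let $(t_j,U_j)$ be admissible, with $U_j\in K_{n_j}$, $t_j\to\infty$ and $\pi t_j/n_j\to L\in[0,L_2]$. Along a subsequence, $W_j(o+\cdot)$ converges in $C^1_{\rm loc}$ to a profile of half period $L$, or to $w_0$ if $L=0$. Moreover $(t_j,U_j)\in\cO$ for large $j$.
\end{lemma}

\begin{proof}
The densities are bounded by $2^q$ and supported in $Q_{t_j}$. Integrating in the angle, we get
\begin{equation}\label{grad}
|\nabla U_j|\le C\int_{|y'|<R}\frac{dy'}{|y-y'|}\le\frac{C}{1+|y|}\qquad\text{for }|y|\le t_j/2 .
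\end{equation}
In particular $\kappa_jt_j$ is bounded. By elliptic estimates, $W_j(o+\cdot)$ subconverges to $w=u+\beta y_1$, where $y\in\R^2$, $s=x_2$, and
\[
-\Delta u=4\pi\rho,\qquad\rho=w_+^q\mathbf 1_{\{|y|<R\}},\qquad|\nabla u|\le C/(1+|y|).
\]
We have $w(0)=1$, $\nabla_yw(0)=0$, and $w\le0$ on $\{|y|=R\}$. The limit is even and $2L$-periodic in $s$, and nonincreasing on $(0,L)$. If $L=0$ it is independent of $s$, and we regard it as having half period $L_2$.

Integrate over one period. We have $\int\rho\,\partial_1w=0$, because $w_+^{q+1}$ vanishes for $|y|=R$. Also $\int\rho\,\partial_1u=0$, because $\Delta u\,\partial_1u$ is the divergence of a field of size $O(|y|^{-2})$. Hence $\beta=0$. Outside the cylinder $w$ is then harmonic, and $w=-m\log|y|+\text{const}+o(1)$ with $m>0$. So it is negative there, and $\rho=w_+^q$ everywhere.

We now move planes, as in \cite{Fr}. For a unit vector $e\in\R^2$ let $H_\tau=\{y\cdot e>\tau\}$, and let a superscript $\tau$ denote reflection in $\partial H_\tau$. If $\rho^\tau\ge\rho$ in $H_\tau$, then $w^\tau-w$ is superharmonic in $H_\tau$ and vanishes on the boundary and at infinity. So either it is zero, or it is positive and $\partial_ew<0$ on $\partial H_\tau$. In the second case $\rho^{\tau'}\ge\rho$ in $H_{\tau'}$ for $\tau'$ near $\tau$, since the support of $\rho$ is compact modulo the period. Starting from $\tau=R$ we thus reach a plane of symmetry, beyond which $\partial_ew<0$. It follows that $w$ is radial and strictly decreasing about a line parallel to the $s$ axis. This line is $\{y=0\}$, because $\nabla_yw(0)=0$. So $w$ is a profile.

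By Lemma \ref{lem:prof} and periodicity, $W_j<2$ in $\overline Q_{t_j}$ and $W_j<0$ on $\partial Q_{t_j}$ for large $j$. It remains to check that $\kappa_j>0$. The field $Z=(x_1,x_2,-2x_3)$ is divergence free, so $\int\rho_j\,Z\cdot\nabla W_j=0$. This reads
\[
2\kappa_j\int\rho_jr^2\,dx=\int\rho_j(x)\Big(U_j(x)-3\int\rho_j(x')\frac{(x_3-x_3')^2}{|x-x'|^3}\,dx'\Big)dx .
\]
The inner integral is bounded, since $|x_3-x_3'|\le2R$. On the other hand $\rho_j\ge2^{-q}$ on a ball of fixed radius about $o$ and on its $n_j$ rotated copies, whose spacing is bounded. Hence $U_j\ge c\log t_j$ in $Q_{t_j}$, and $\kappa_j>0$ for large $j$.
\end{proof}

\begin{lemma}\label{lem:rings}
For large $t$ the axisymmetric admissible pairs are regular solid tori, and their total index in $X_0$ is $\pm1$.
\end{lemma}

\begin{proof}
These pairs belong to every cone $K_n$. By Lemma \ref{lem:limit} their cross sections converge to $w_0$ in $C^1$ as $t\to\infty$, which gives the first claim.

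Let $D=\{|y|<R\}\subset\R^2$, and let $Y$ be the space of continuous functions on $\overline D$ which are even in $y_2$. On $X_0$ we have $T=F\circ\Pi$, where $\Pi U=W|_{\overline D}\in Y$ and $Fw=\cN(w_+^q\mathbf 1_{Q_t})$. By commutativity, the required index is that of $\Pi\circ F$ in a small ball about $w_0$ in $Y$. By \eqref{grad} and Liouville's theorem, as $t\to\infty$ this map converges uniformly on the ball to
\[
\widehat Tw=1+\mathcal L(w_+^q),\qquad \mathcal Lf=u-u(0)-y_1\partial_1u(0),\qquad u=-2\log|\cdot|*(f\mathbf 1_D).
\]
So it suffices to show that $w_0$ is an isolated fixed point of $\widehat T$ with index $\pm1$.

For $q\le1$ we have $|(w_0+h)_+^q-(w_0)_+^q|\le C|h||w_0|^{q-1}$, and $|w_0|^{q-1}\in L^\sigma(D)$ for some $\sigma>1$. By dominated convergence, $w\mapsto w_+^q$ is differentiable at $w_0$ with values in $L^\sigma(D)$, and in $L^\infty$ near the origin. For $q>1$ this is clear. Hence $\widehat T$ is differentiable at $w_0$, with derivative $h\mapsto\mathcal L(\mu_0h)$, where $\mu_0=qw_0^{q-1}\mathbf 1_{\{w_0>0\}}$.

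Let $h=\mathcal L(\mu_0h)$, and extend $h$ to $\R^2$ by this formula. Then $-\Delta h=4\pi\mu_0h$, $h(0)=0$ and $\partial_1h(0)=0$. Expand $h=\sum h_k(\varrho)\cos k\varphi$ in polar coordinates. The conditions at the origin give $h_0=h_1=0$. The function $z=-w_0'>0$ solves the equation of the mode $k=1$. For $k\ge2$ the quotient $f=h_k/z$ therefore satisfies
\[
(\varrho z^2f')'=(k^2-1)z^2f/\varrho ,
\]
and it tends to zero at $0$ and at $\infty$. So $f=0$. Thus $h=0$, and the Leray--Schauder formula concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:ring}]
We claim that there is $L_1\in(0,L_2)$ such that, for large $n$, every admissible pair with $t=nL_1/\pi$ is regular and has $\lambda_n<1$. Otherwise we find a sequence of counterexamples with $t_j\to\infty$ and $\pi t_j/n_j\to0$. By Lemma \ref{lem:limit} they converge to $w_0$, so they are regular. The proof of Lemma \ref{lem:tame} gives $\mu_j(B_s(x))\le Cs^2$ near $o$. By periodicity, $\mu_j(S_{n_j})\le Ct_j/n_j\to0$. Then \eqref{small} and \eqref{bounds} yield $\lambda_{n_j}\to0$, a contradiction.

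Let $n$ be large, and put $a=nL_1/\pi$, $b=nL_2/\pi$. By Lemma \ref{lem:limit} the admissible pairs with $t\in[a,b]$ lie in $\cO$, so they form a compact set of fixed points. Let $\cA$ consist of the axisymmetric ones. We have $\lambda_n<1$ on $\cA_a$ by the claim. We have $\lambda_n>1$ on $\cA_b$ by Lemmas \ref{lem:tube} and \ref{lem:prof}, since a long tube of the limit is also one of $W_j$ for large $j$. In view of Lemma \ref{lem:rings}, Proposition \ref{prop:bif} provides a component $\cC$ of $\Sigma$. Its image under $(t,U)\mapsto(\sqrt\kappa,U)$ is the set $\cC_n$, and \emph{i)} follows.

Both alternatives of the proposition force $\cC$ to leave the strip $\{a\le t\le b\}$. It cannot meet $\{t=a\}$, because regular points of $\Sigma$ have $\lambda_n=1$. So it contains a point with $t=b$, which is not axisymmetric because $\lambda_n>1$ on $\cA_b$.

Let $q<5$, and consider such points along any sequence $n\to\infty$. By Lemma \ref{lem:tube}, a limit profile $w$ has no long tube. Hence $w(0,L_2)<0$ by Lemma \ref{lem:prof}. In particular $w$ depends on $s$, and the strong maximum principle gives $\partial_sw<0$ for $0<s<L_2$. Thus the set $\{w>0,\ |s|\le L_2\}$ stays away from the planes $s=\pm L_2$, and $y\cdot\nabla_yw+s\,\partial_sw<0$ on its boundary. It is therefore regular and diffeomorphic to a ball. By $C^1$ convergence, the same holds for each of the $n$ pieces of $\Omega$ when $n$ is large. This proves \emph{ii)}.
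\end{proof}

We pass to the spheroidal setting, where the liquid limit is singular and the index has to be computed by hand.

\begin{lemma}\label{lem:local}
Let $(t_0,U_0)$ be a nondegenerate spheroid. There are a ball $\mathcal B\subset X_0$ about $U_0$ and $\delta>0$ such that, for $0\le q\le\delta$ and $|t-t_0|\le\delta$, the map $T(t,\cdot)$ has exactly one fixed point in $\overline{\mathcal B}$. This point lies in $\mathcal B$, has index $\pm1$, and depends continuously on $(q,t)$.
\end{lemma}

\begin{proof}
Let $E$, $W_0$ and $\mu_0$ be the set, the function and the measure of the spheroid. The measures $\mu^\sigma=\sigma^{-1}\mathbf 1_{E\cap\{W_0<\sigma\}}dx$ converge tamely to $\mu_0$ as $\sigma\to0$. Let $\nu$ be an average of measures $\mu^\sigma$ and of measures associated with triples $(q,t,U)$, $U\in X_0$, where $\sigma$, $q$, $|t-t_0|$ and $\|U-U_0\|$ are at most $\e$. If $\e$ is small, then
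\begin{equation}\label{triv}
h\in X_0,\quad h=\cN\big((h-h(0))\nu\big)\quad\Longrightarrow\quad h=0 .
\end{equation}
Otherwise, by Lemma \ref{lem:tame}, normalized solutions would subconverge as $\e\to0$ to a nonzero solution of \eqref{lin}. Let $\mathcal B$ have radius $\e$.

For $U^1,U^2\in\overline{\mathcal B}$ and $h=U^1-U^2$ we have
\[
T(t,U^1)-T(t,U^2)=\cN\big((h-h(0))\bar\mu\big),
\]
where $\bar\mu$ is the average of $\mu$ along the segment joining $U^1$ and $U^2$. For $q>0$ this is the fundamental theorem of calculus, and for $q=0$ it follows by passing to the limit. So \eqref{triv} gives uniqueness.

At $(q,t)=(0,t_0)$, join $T$ linearly to the compact affine map
\[
U_0+h\mapsto U_0+\cN\big((h-h(0))\mu^\e\big).
\]
By \eqref{triv}, $U_0$ is the only fixed point in $\overline{\mathcal B}$ along this homotopy. Hence its index is $\pm1$. The remaining claims follow from homotopy invariance and compactness, for $\delta$ small.
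\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:jac}]
Apply Lemma \ref{lem:local} at the spheroid $\xi_n$ of Lemma \ref{lem:mac}. For $q=0$ the fixed points include the nearby spheroids. By uniqueness, $\xi\mapsto\omega^2$ is injective near $\xi_n$. So there is an interval $[a,b]\subset(0,\infty)$, with $t_0$ in its interior, over which the fixed points are spheroids, and $\lambda_n-1$ vanishes only at $t_0$ and changes sign there.

By Lemmas \ref{lem:tame} and \ref{lem:lambda}, the signs at $a$ and $b$ persist for small $q>0$. Proposition \ref{prop:bif} applies to the curve $\cA$ of fixed points in $[a,b]\times\mathcal B$, and gives the set $\mathcal D_n$. Since $\lambda_n=1$ at the bifurcation point $P_n$, this point tends to $(t_0,U_0)$ as $q\to0$. That proves \emph{i)}. It also proves \emph{ii)}, because $[a,b]\times\mathcal B$ does not depend on $q$.

For $n=2$, all the spheroids on the compact arc $\xi_2\le\xi\le\infty$ are nondegenerate. Cover this arc by finitely many of the neighborhoods of Lemma \ref{lem:local}. For small $q$ the local curves are close to the arc, so by uniqueness they agree on the overlaps. They form a curve from $P_2$ to a fixed point with $t=0$. The index computation of Lemma \ref{lem:local}, repeated among radial functions, shows that this last point is radial. So it is the Lane--Emden sphere, and \emph{iii)} follows.
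\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:soft}]
At the sphere, $-\partial_2U$ is a positive solution of $h=Ah$ in the half space $S_1$. By Lemma \ref{lem:lambda}, $\lambda_2<\lambda_1=1$ there. Since $q\ge1$, Lemma \ref{lem:convex} and the continuity of $\lambda_2$ give $\lambda_2<1$ on the whole of $\mathcal S$. Hence $\lambda_m<1$ on $\mathcal S$ for every $m\ge2$.

Suppose that non-axisymmetric stars $(\omega_j,U_j)\in\mathcal R$, each invariant under a nontrivial rotation, converge to a point of $\mathcal S$. The functions $V_j=\partial_\theta U_j\not\equiv0$ solve $V_j=\cN(V_j\mu_j)$, and their angular Fourier modes of order $0$ and $\pm1$ vanish. By Lemma \ref{lem:tame}, $V_j/\|V_j\|_\infty$ subconverges to some $V\not\equiv0$ with the same vanishing modes and with $V=\cN(V\mu)$. Since $\mu$ is axisymmetric, each Fourier component of $V$ solves this equation. After a rotation we obtain a nonzero solution $f(r,x_3)\sin m\theta$ with $m\ge2$. Then $\lambda_m\ge1$ by Lemma \ref{lem:lambda}, a contradiction. This proves \emph{i)}.

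The convexity in \emph{ii)} is given by Lemma \ref{lem:convex}. For a convex function on $[0,\infty)$, a bounded component of the positivity set is an interval starting at $0$, on which the function is strictly decreasing. Applying this to $W$ as a function of $r^2$, at each height $x_3$, completes the proof.
\end{proof}

\end{document}
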